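\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\Zf}{Z^{\mathrm{full}}}
\newcommand{\Zl}{Z^{\mathrm{line}}}
\newcommand{\Var}{\operatorname{Var}}

\title[A sharp depinning transition with arbitrary boundary weights]{A sharp depinning transition for the half-space log-gamma polymer with arbitrary boundary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

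\begin{document}

\begin{abstract}
We study the log-gamma polymer in an octant whose boundary carries the weights $e^{\beta+\omega_i}$, where the $\omega_i$ are i.i.d.\ with any law having finite moments. This includes a constant attraction to the wall, for which no exact solution is known. We prove that the depinning transition is sharp: for every $\beta$ below the threshold $\beta_c$ at which the wall starts to change the limiting free energy, the polymer touches the wall a bounded number of times. As an application, for every $\beta<\beta_c$ the point-to-point and point-to-line free energies have GSE and GUE Tracy--Widom fluctuations, with constants that do not depend on the wall. Fluctuations are Gaussian for $\beta>\beta_c$. At $\beta_c$ they are of order $N^{1/3}$ and the GSE limit fails.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

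\subsection{Preface}
Kardar \cite{Kar85} predicted that bulk disorder detaches a directed polymer from an attractive wall unless the attraction exceeds a threshold. Baik and Rains \cite{BR01} found the fluctuations on both sides of this threshold for solvable models at zero temperature, see also \cite{BBCS18}. The point-to-point free energy follows the GSE Tracy--Widom law in the unbound phase, the GOE law at the threshold, and a Gaussian law in the bound phase. At positive temperature, the transition was first established by Barraquand and Wang \cite{BW23} for the point-to-line log-gamma polymer, where the unbound phase has GUE fluctuations. Imamura, Mucciconi and Sasamoto \cite{IMS22} then treated the point-to-point case. Much more is now known about these models \cite{BCD25,DZ24,DS24,Zha26}, and the scaling limit of half-space exponential last passage percolation has been constructed \cite{DZ26}.

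\medskip

In all these works the law of the boundary weights belongs to a special family, matched to the law of the bulk. The transition should not depend on this choice. For general weights, Ginsburg \cite{Gin24} proved that a wall which increases the limiting free energy pins the polymer and produces Gaussian fluctuations. The opposite direction is a question of sharpness. A wall may leave the limiting free energy unchanged and still contribute at the order $N^{1/3}$ of the fluctuations. Nothing in the definition of the threshold prevents this from happening on a whole interval of attraction strengths. Comparison with a solvable wall can handle some very repulsive walls, but there is no reason for it to reach the threshold, whose value is unknown.

\medskip

In this paper we rule out such an intermediate phase. We keep inverse-gamma weights in the bulk, with any shape parameter, and put arbitrary i.i.d.\ weights on the wall. We prove that the limit laws of \cite{BW23,IMS22} for the unbound phase hold at every point below the threshold, and that the GSE law fails at the threshold itself. The wall is not assumed to be close to a solvable one. To our knowledge, Tracy--Widom fluctuations throughout the unbound phase had not been proved for any wall outside the solvable families. We do not identify the limit law at the threshold, see Section \ref{sec:critical}.

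\subsection{The log-gamma polymer with a general wall}
We write $W\sim\operatorname{Gamma}^{-1}(\theta)$ if $1/W$ has density $x^{\theta-1}e^{-x}/\Gamma(\theta)$ on $(0,\infty)$. The polymer with these weights was introduced in \cite{Sep12}.

\begin{definition}\label{def:model}
Fix $\alpha>0$ and $\beta\in\mathbb R$. Let $(\omega_i)$ be i.i.d.\ real random variables with $\E|\omega_i|^p<\infty$ for all $p\geq1$. Consider independent weights
\[
W_{i,j}\sim\operatorname{Gamma}^{-1}(2\alpha)\quad\text{for } i<j,\qquad W_{i,i}=e^{\beta+\omega_i}.
\]
The weight of an up-right path started at $(0,0)$ and confined to $\{0\leq i\leq j\}$ is the product of the $W_{i,j}$ over its vertices other than the origin. The \emph{point-to-point partition function} $Z_N$ is the total weight of the paths ending at $(N,N)$. The \emph{point-to-line partition function} $\Zl_N$ is the total weight of the paths with $2N$ steps. The \emph{polymer measure} $\Q_N$ gives each path ending at $(N,N)$ a probability proportional to its weight. We also write $\Q_N(\cdot)$ for the corresponding expectation.
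\end{definition}

The case $\omega_i=0$ is a wall with constant attraction. The solvable case is $W_{i,i}\sim\operatorname{Gamma}^{-1}(\theta_0)$. Let $\psi$ be the digamma function, and set
\[
f=-2\psi(\alpha),\qquad \sigma=(-\psi''(\alpha))^{1/3}.
\]

\begin{definition}\label{def:threshold}
The \emph{excess free energy} and the \emph{threshold} are
\[
F(\beta)=\lim_{N\to\infty}\frac1N\E\log Z_N-f,\qquad \beta_c=\inf\{\beta: F(\beta)>0\}.
\]
The \emph{number of contacts} $\mathcal C$ of a path ending at $(N,N)$ is the number of its vertices $(i,i)$ with $0<i<N$. The \emph{binding energy} is
\[
\Delta_N=-\log\Q_N(\mathcal C=0).
\]
\end{definition}

Thus $\Delta_N\geq0$ is the free energy lost by forbidding contacts. The limit defining $F$ exists by superadditivity, and $F$ is nonnegative, nondecreasing and convex.

\subsection{A sharp transition}
Our main result gives the order of the binding energy for every $\beta$.

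\begin{theorem}\label{main}
For any $\alpha$ and any law of the $\omega_i$ as in Definition \ref{def:model}, the threshold $\beta_c$ is finite, and there are constants $c,C>0$ such that the following holds.
\begin{enumerate}
\item If $\beta<\beta_c$, the sequence $(\Delta_N)$ is tight. So is $\big(\Q_N(e^{\varepsilon\mathcal C})\big)$ for every $0<\varepsilon<\beta_c-\beta$.
\item If $\beta=\beta_c$, then $cN^{1/3}\leq\E\Delta_N\leq CN^{1/3}$ for all $N\geq2$.
\item If $\beta>\beta_c$, then $\E\Delta_N\sim NF(\beta)$, and $0<F(\beta)\leq C(\beta-\beta_c)^{4/3}$.
\end{enumerate}
\end{theorem}

\begin{remark}
By Lemma \ref{lem:fkg} below, $\Delta_N$ bounds the cost of forbidding contacts for all choices of endpoints at once. Hence, for $\beta<\beta_c$, all free energies across a time interval of length $N$ are within one tight random variable of those of a solvable model. Part (3) shows that $F'(\beta_c)=0$, so the transition is never of first order.
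\end{remark}

The proof uses no formula for the model with a general wall. We allow contacts up to time $N$ and replace the rest of the path by the stationary profile of the polymer without contacts, which is explicit \cite{BC23}. Let $\chi_N(\beta)$ be the mean free energy that the wall contributes in this geometry. For $\beta\leq\beta_c$ we prove a finite-size criterion, valid for all $N$ and all large $n$,
\begin{equation}\label{eq:criterion}
\chi_N\leq Cn^{1/3}+C\Big(\frac{\E\Delta_n}{n^{1/3}}\Big)^{1/2}\big(\chi_N+n^{1/3}\big),
\end{equation}
and a differential inequality,
\begin{equation}\label{eq:diff}
\partial_\beta\chi_N\geq c\,\chi_N\log\chi_N\qquad\text{whenever }\chi_N\geq C.
\end{equation}
Since $\chi_N(\beta_c)\leq CN^{1/3}$, inequality \eqref{eq:diff} gives $\chi_N=o(N^{1/3})$ below $\beta_c$. We then use \eqref{eq:criterion} to improve this to a bound independent of $N$.

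\medskip

Both inequalities come from one estimate, Theorem \ref{thm:near}. Let the time at which the wall is switched off run from $0$ to $N$. Informally, the polymer is near the wall at that time in at most $C(1+\chi_N/n^{1/3})$ blocks of length $n$. The reason is that each such block would lose an energy of order $n^{1/3}$ if the wall were pushed inwards by $n^{2/3}$, while stationarity bounds the total loss. It follows that at every scale with $n^{1/3}\ll\chi_N$, the energy $\chi_N$ is collected in portions of order $n^{1/3}$. For each portion we tilt the stationary profile to create a near tie, in which the later contacts cause the earlier ones. Every scale then contributes $c\chi_N$ to the mean number of contacts, which is $\partial_\beta\chi_N$.

\begin{remark}
Several parts of this strategy have ancestors.
\begin{itemize}
\item Differential inequalities and finite-size criteria are the classical route to sharpness in percolation \cite{Men86,AB87,DT16}.
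\item Accumulating gains over many scales is the main idea in the solution of the slow bond problem \cite{BSS14}. There one perturbs a solvable model, whereas here we work at an unknown value of $\beta$.
\item Counting near records through the mean of a running maximum goes back to Molchan \cite{Mol99}. Theorem \ref{thm:near} is in the same spirit.
\end{itemize}
\end{remark}

\subsection{Asymptotics}
Let $F_{\mathrm{GUE}}$ and $F_{\mathrm{GSE}}$ be the Tracy--Widom distribution functions, the latter normalized as in \cite[Definition 6.4]{IMS22}.

\begin{theorem}\label{main2}
Consider the model of Definition \ref{def:model}.
\begin{enumerate}
\item If $\beta<\beta_c$, then for all $x\in\mathbb R$,
\[
\lim_{N\to\infty}\PP\Big(\frac{\log Z_N-fN}{\sigma N^{1/3}}\leq x\Big)=F_{\mathrm{GSE}}(x),\qquad
\lim_{N\to\infty}\PP\Big(\frac{\log \Zl_N-fN}{\sigma N^{1/3}}\leq x\Big)=F_{\mathrm{GUE}}(x).
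\]
\item If $\beta=\beta_c$, both rescaled free energies in (1) are tight. Every subsequential limit of the first has a strictly larger mean than $F_{\mathrm{GSE}}$.
\item If $\beta>\beta_c$, there is $\varsigma=\varsigma(\beta)>0$ such that
\[
\frac{\log Z_N-(f+F(\beta))N}{\varsigma\sqrt N}\qquad\text{and}\qquad\frac{\log \Zl_N-(f+F(\beta))N}{\varsigma\sqrt N}
\]
both converge in distribution to a standard Gaussian variable.
\end{enumerate}
\end{theorem}

\begin{remark}
The point-to-point statement in part (3) is essentially the theorem of \cite{Gin24}. That paper assumes positive log-weights with unbounded support, which excludes a constant wall, so we include a short proof.
\end{remark}

\subsection{The critical point}\label{sec:critical}
The solvable case suggests that at $\beta_c$ the point-to-point limit is the GOE law for every wall, and that $F(\beta)$ is of order $(\beta-\beta_c)^2$. We prove neither statement. Our method also needs the solvability of the bulk, which enters through Propositions \ref{prop:known} and \ref{prop:stat}.

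\subsection{Outline}
Section \ref{sec:prelim} collects results on the solvable models and derives a priori estimates. In Section \ref{sec:near} we bound the number of approaches to the wall and prove \eqref{eq:criterion}. Section \ref{sec:proof} contains the proofs of \eqref{eq:diff} and Theorem \ref{main}. Theorem \ref{main2} is proved in Section \ref{sec:asym}.

\section{Stationary measures and a priori estimates}\label{sec:prelim}

Constants $c,C,C_p$ may depend on $\alpha$ and on the law of the $\omega_i$. For a random variable $X$ and a number $h>0$, we write
\[
X\preceq h\quad\text{if}\quad \|X_+\|_{L^p}\leq C_p\,h\ \text{ for all }p\geq1,
\]
with constants uniform in the lengths and positions involved. The maximum of $L$ such variables is $\preceq L^\varepsilon h$ for each fixed $\varepsilon>0$. To a time length $n$ we always associate
\[
r=\lfloor n^{2/3}\rfloor,\qquad u=\sqrt r .
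\]

\subsection{Transfer matrices}
Give the vertex $(i,j)$ the position $x=j-i$ and the time $t=j$. Extend the independent weights to all $x\geq0$, $t\in\mathbb Z$, and put $w(x,t)=e^{\psi(\alpha)}W_{t-x,t}$. A path is encoded by the positions $X_v$ of its last vertex in each column $v$. They satisfy $0\leq X_v\leq X_{v-1}+1$, and a contact at time $v$ means $X_v=0$. Define
\begin{equation}\label{eq:transfer}
Z_{s,t}(x,y)=\sum_{X_s=x,\,X_t=y}\ \prod_{v=s+1}^{t}\ \prod_{z=X_v}^{X_{v-1}+1}w(z,v).
\end{equation}
These matrices satisfy $Z_{s,v}Z_{v,t}=Z_{s,t}$, and $Z_N=e^{fN}Z_{0,N}(0,0)$. We write $\langle H,G\rangle=\sum_yH(y)G(y)$.

Let $Z^I_{s,t}$ be the sum \eqref{eq:transfer} restricted to paths with $X_v\in I$ for $s<v\leq t$, and let $Z^{>\ell}=Z^{(\ell,\infty)}$. Let $\Zf$ be the same sum over all positions in $\mathbb Z$, with i.i.d.\ weights $w^{\mathrm{full}}$ that equal $w$ for $x\geq1$. For $1\leq y\leq t-s$, set
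\[
\Delta_{s,t}(y)=\log\frac{Z_{s,t}(0,y)}{Z^{>0}_{s,t}(0,y)},\qquad \Delta_{s,t}=\Delta_{s,t}(1).
\]
Since $Z_{s,t}(x,0)=w(0,t)Z_{s,t}(x,1)$, we have $\Delta_N=\Delta_{0,N}$.

\begin{lemma}\label{lem:fkg}
Consider a polymer measure on a time interval containing $[s,t]$, with arbitrary nonnegative weights on its endpoints, finitely many starting points, and contacts possibly forbidden at some times.
\begin{enumerate}
\item Increasing functions of the path are positively correlated. In particular, forbidding more contacts can only lower the probability of a contact at a given time.
\item The probability of having no contact in $(s,t)$ is at least $e^{-\Delta_{s,t}}$. Moreover $\Delta_{s,t}(y)$ is nonincreasing in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The innermost product in \eqref{eq:transfer} is a function of $X_{v-1}$ times a function of $X_v$. The set of paths is closed under pointwise minimum and maximum. So the FKG inequality applies and gives (1). Given $X_s=x$ and $X_t=y$, the law of the path in between depends on $x,y$ only through the constraints $X_{s+1}\leq x+1$ and $X_{t-1}\geq y-1$. By (1), the conditional probability of no contact is nondecreasing in $x$, in $y$, and in the set of forbidden times. It is the same for $y=0$ and $y=1$. This gives (2).
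\end{proof}

\subsection{Results on the solvable models}
Paths without contacts live in $\{i<j\}$. Up to a translation, this is the solvable half-space model with $\operatorname{Gamma}^{-1}(2\alpha)$ weights on its boundary, which lies in the unbound phase.

\begin{proposition}\label{prop:known}
The following results are known.
\begin{enumerate}
\item \cite[Section 3.3.1]{BSS24} There are numbers $g_n(k)$ with $ck^2/n\leq g_n(k)\leq Ck^2/n$ such that
\[
\big|\log\Zf_{0,n}(x,y)+g_n(x-y)\big|\preceq n^{1/3}\qquad\text{for }|x-y|\leq n/2.
\]
\item \cite[Theorem 1.2]{BCD21} The law of $\log\Zf_{0,n}(0,0)/(\sigma n^{1/3})$ converges to $F_{\mathrm{GUE}}$.
\item \cite[Theorem 6.9]{IMS22} The law of $\log Z^{>0}_{0,n}(0,1)/(\sigma n^{1/3})$ converges to $F_{\mathrm{GSE}}$.
\item \cite[Theorem 1.10]{BW23} Let $Z^{\mathrm{line},>0}_n$ be the part of $\Zl_n$ coming from paths that never return to the diagonal. The law of $(\log Z^{\mathrm{line},>0}_n-fn)/(\sigma n^{1/3})$ converges to $F_{\mathrm{GUE}}$.
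\end{enumerate}
\end{proposition}

Part (1) is the moment form of the upper and lower tail bounds, which are uniform over directions bounded away from the axes. The bounds on $g_n$ express the curvature of the explicit limit shape. We also use the standard facts that $F_{\mathrm{GUE}}$ has full support and that $F_{\mathrm{GSE}}$ has negative mean.

\medskip

Let $(a_i,b_i)_{i\geq0}$ be independent of each other and of the weights, each distributed as $e^{\psi(\alpha)}\operatorname{Gamma}^{-1}(\alpha)$. Then $\E\log a_i=0$. Define
\[
G_\ell(y)=\sum_{m=\ell}^{y}(a_\ell\cdots a_m)(b_m\cdots b_y)\quad\text{for }y\geq\ell,\qquad G_\ell(y)=0\quad\text{for }y<\ell .
\]
For $k<\ell$, dropping terms and applying Doob's inequality give respectively
\begin{equation}\label{eq:G}
G_k\geq a_k\cdots a_{\ell-1}\,G_\ell,\qquad \max_{k\leq y\leq\ell}|\log G_k(y)|\preceq\sqrt\ell .
\end{equation}

\begin{proposition}[{\cite[Theorem 1.8]{BC23}}]\label{prop:stat}
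Let $\widetilde G=Z^{>\ell}_{s,t}G_\ell$. Then $\widetilde G/\widetilde G(\ell)$ has the same law as $G_\ell/G_\ell(\ell)$, and $\E\log\widetilde G(\ell)=\E\log G_\ell(\ell)=0$.
\end{proposition}

\begin{proof}
It suffices to take $\ell=0$ and $t=s+1$. The process $e^{-\psi(\alpha)y}G_0(y)/G_0(0)$ is the stationary process $z_{\alpha,0}$ of \cite{BC23}. The map $\widetilde G(x)=\sum_{y=1}^{x+1}G_0(y)\prod_{z=y}^{x+1}w(z,t)$ is one step of their recursion, up to the normalization of the weights. This gives the first claim. Next, $\widetilde G(0)=w(1,t)\,a_0a_1b_0b_1(1/a_1+1/b_0)$. The logarithms of the first and last factors have means $\psi(\alpha)-\psi(2\alpha)$ and $\psi(2\alpha)-\psi(\alpha)$, which gives the second claim.
\end{proof}

\begin{definition}
Let $H_t=Z_{0,t}(0,\cdot)$. For $t\geq\ell$, set
\[
\phi_\ell(t)=\E\log\langle H_t,G_\ell\rangle,\qquad \chi_t=\phi_0(t).
\]
\end{definition}

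By Proposition \ref{prop:stat},
\begin{equation}\label{eq:mart}
\E\log\langle H_s,Z^{>\ell}_{s,t}G_\ell\rangle=\phi_\ell(s)\qquad\text{for }\ell\leq s\leq t.
\end{equation}
Hence $\phi_\ell(t)$ is nondecreasing in $t$. Moreover $\chi_0=0$, $\chi_t\geq\E\log Z_{0,t}(0,0)$, and $\phi_\ell(t)\leq\chi_t$ by \eqref{eq:G}.

The next lemma lets us move the far part of $G_0$ by an amount of order $\sqrt r$ at a bounded cost.

\begin{lemma}\label{lem:tilt}
Let $r\geq2$ be an integer, $u=\sqrt r$ and $|\lambda|\leq u$. Let $T_\lambda$ multiply $a_i$ and $b_i$ by $e^{\lambda/u}$ for $r/2<i\leq r$.
\begin{enumerate}
\item The derivative $\partial_\lambda\log(G_0(y)\circ T_\lambda)$ lies in $[0,u]$. It vanishes for $y\leq r/2$ and is at least $u/2$ for $y\geq r$.
\item Let $\Sigma=e^{\psi(\alpha)}\sum_{r/2<i\leq r}(1/a_i+1/b_i)$ and $\gamma_0=|\Sigma-\E\Sigma|/u\preceq1$. There is a random variable $\rho_\lambda\geq e^{-C(\lambda^2+|\lambda|\gamma_0)}$ such that $\E\Psi=\E[\rho_\lambda\,\Psi\circ T_\lambda]$ for all $\Psi\geq0$.
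\end{enumerate}
\end{lemma}

\begin{proof}
For (1), count the modified factors in each term of $G_0(y)$. For (2), a change of variables in the Gamma densities gives $\log\rho_\lambda=(1-e^{-\lambda/u})\Sigma-(\lambda/u)\E\Sigma$, and $\E\Sigma\leq Cu^2$.
\end{proof}

\subsection{A priori estimates}
Estimates like Lemmas \ref{lem:upper} and \ref{lem:lower} are standard, see for instance \cite{BSS24}. We derive the forms we need from Proposition \ref{prop:known}. We use Ottaviani's inequality in the following form. Suppose that $A_i+B_i\leq Y$ for $i=1,\dots,L$, that $B_i$ is independent of $(A_j)_{j\leq i}$, and that $\PP(B_i\geq-h)\geq1/2$. Considering the first $i$ with $A_i>x$ gives
\begin{equation}\label{eq:ott}
\PP(\max_iA_i>x)\leq2\,\PP(Y>x-h).
\end{equation}
In our applications $B_i$ is the free energy of an extension of the paths counted by $A_i$.

\begin{lemma}\label{lem:upper}
There is $n_0$ such that for $n\geq n_0$,
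\[
\log\sum_{v=0}^n\sum_{y\in\mathbb Z}e^{|y|/u}\Zf_{v,n}(0,y)\preceq u,\qquad
\log\sum_{v=0}^n\sum_{x\in\mathbb Z}e^{|x|/u}\Zf_{0,v}(x,0)\preceq u .
\]
\end{lemma}

\begin{proof}
Fix $k\in\mathbb Z$, consider endpoints with $|y-kr|\leq r$, and let $m=2(n+|k|r)$. Extend the paths forwards to position $kr$ at time $n+m$, and then backwards to position $0$ at time $0$. Two applications of \eqref{eq:ott} and Proposition \ref{prop:known}(1) give
\[
\max_{v,\ |y-kr|\leq r}\log\Zf_{v,n}(0,y)+cu\min(k^2,|k|u)\preceq m^{1/3}\leq Cu(1+|k|)^{1/3}.
\]
So there is one variable $0\leq\zeta\preceq1$ such that the left side is at most $u\zeta(1+|k|)^{1/2}$ for all $k$. If $n_0$ is large, then $c\min(k^2,|k|u)\geq3|k|-C$. Each term of the first sum with $|y-kr|\leq r$ is then at most $\exp(u(\zeta^2+C-|k|))$, and there are at most $Cn^2$ such terms. Summing over $k$ proves the first bound. For the second, exchange the roles of the two ends.
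\end{proof}

We enlarge $n_0$ so that $n_0\geq8$. Splitting a path at a time when $X_v=z$ gives the following consequence. For $m\geq n_0$ and fixed $x,y,z$, the paths counted by $\Zf_{0,m}(x,y)$ that take the value $z$ have total weight at most
\begin{equation}\label{eq:exit}
\exp\big(\zeta m^{1/3}-|x-z|\,m^{-1/3}\big),\qquad\zeta\preceq1 .
\end{equation}
Since $X_v$ increases by at most one at each step, a path that leaves an interval $I$ and returns to it must take the value $\min I-1$ or $\max I+1$.

\begin{lemma}\label{lem:lower}
Fix $A\geq1$. The following holds with constants depending on $A$.
\begin{enumerate}
\item Let $n\geq1$, let $I\subset[1,\infty)$ be an interval with at least $r/A$ sites, and let $x,y\in I$ satisfy $|x-y|\leq\min(Ar,n)$. Then $-\log Z^I_{0,n}(x,y)\preceq u$.
\item Let $n\geq n_0$ and $0\leq x<r$. With probability at least $c$, the paths with $X_0=x$, $X_n=r$ and $1\leq X_v<r$ for $0<v<n$ have total weight at least $e^{Au}$.
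\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $n$ a single path proves both claims, since the bulk weights have unbounded support. Assume that $n$ is large.

(1) Suppose first that $x$ and $y$ are at distance at least $cr$ from $I^c$. For $C\leq L\leq\sqrt n$, cut the time interval into $L$ pieces of length about $m=n/L$, and force the path through the rounded linear interpolation between $x$ and $y$. By Proposition \ref{prop:known}(1) and \eqref{eq:exit}, the following holds in all pieces with probability at least $1-C_pL^{-p}$. The full partition function is at least $\exp(-L^{1/2}m^{1/3})$, and the paths leaving $I$ weigh at most $\exp((L^{1/2}-cL^{2/3})m^{1/3})$. Hence
\[
\PP\big(\log Z^I_{0,n}(x,y)<-CL^2u\big)\leq C_pL^{-p}.
\]
For $L>\sqrt n$ the same bound follows from a single path, whose log-weight has absolute value $\preceq n$.

In general, move from $x$ towards the interior of $I$ through points at distances $1,4,4^2,\dots$ from $x$, spending time $8^j$ on the $j$-th piece. Stop when the distance reaches a small multiple of $r$, and do the same backwards from $y$. The previous case applies to each of these pieces and to the middle one. The losses add up to $\preceq u+\sum_j2^j\leq Cu$.

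(2) Cut the middle third of the time interval into $L$ pieces of length about $m=n/(3L)$, and force the path through $\lfloor r/2\rfloor$ at their ends. Take $L$ large and then $n$ large. By Proposition \ref{prop:known}(2) and \eqref{eq:exit}, each piece has confined weight at least $\exp(m^{1/3})$ with probability bounded below. The pieces are independent and together gain $cL^{2/3}u$. By (1), each of the two other thirds loses at most $Cu$ with probability at least $1/2$, with $C$ independent of $L$. Choose $L$ with $cL^{2/3}\geq A+2C$.
\end{proof}

Taking the first or last step by hand, part (1) extends to $Z^{>0}_{0,n}(0,y)$, and to $Z_{0,n}(x,y)$ with $x,y\geq0$. In the latter case the constants depend on a bound for $|\beta|$. In particular $F\geq0$. Also $F<\infty$, because replacing the wall weights by $w^{\mathrm{full}}$ changes the mean free energy by $O(n)$.

\begin{lemma}\label{lem:wall}
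Let $L_{s,t}=\log Z_{s,t}(0,0)$, and let $J_{s,t}$ be the same quantity for paths with no contact in $(s,t)$. Uniformly for $\beta$ in a bounded set,
\[
\max_{0\leq s<t\leq n}J_{s,t}\preceq u,\qquad \max_{0\leq s\leq t\leq n}L_{s,t}\preceq u+nF(\beta),\qquad \Delta_n\preceq u+nF(\beta).
\]
\end{lemma}

\begin{proof}
We have $J_{s,t}\leq\log\Zf_{s,t}(0,0)+\log(w(0,t)/w^{\mathrm{full}}(0,t))$. Extending paths to $[0,n]$ and using \eqref{eq:ott} twice gives the first bound.

Let $h=u+nF(\beta)$ and let $S$ be the second maximum. Superadditivity gives $\E L_{0,n}\leq nF(\beta)$, and $-L_{s,t}\preceq u$ by Lemma \ref{lem:lower}. Hence $\E(L_{0,n})_+\leq Ch$. By \eqref{eq:ott} applied twice, $\PP(S>C_1h)\leq1/2$ for some $C_1$. We improve this by the argument of Hoffmann-J{\o}rgensen. Let $v_0=0$, and let $v_{k+1}$ be the first $v$ such that $L_{s,v}>C_1h$ for some $s\in[v_k,v]$. These are stopping times, so the number $\nu$ of intervals $[v_k,v_{k+1})$ meeting $[0,n]$ is dominated by a geometric variable. Splitting a path at its first and last contact in each of these intervals gives
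\[
S\leq\nu\big(C_1h+\max_{s<t}(J_{s,t})_++2\log(n+2)\big)\preceq h .
\]
The last bound follows from $\Delta_n=L_{0,n}-\log w(0,n)-\log Z^{>0}_{0,n}(0,1)$.
\end{proof}

\section{Approaches to the wall}\label{sec:near}

In this section we bound how often the polymer is near the wall at the time when the wall is switched off (Theorem \ref{thm:near}). We then deduce the finite-size criterion (Corollary \ref{cor:criterion}).

Fix $N$ and $\beta$. We consider a block $[s,t]$ with $t=s+n$, and we write $H=H_s$. We sum over the position of the block using the notation
\[
\hE[\,\cdot\,]=\sum_{s=0}^N\E[\,\cdot\,],\qquad \hP(\,\cdot\,)=\sum_{s=0}^N\PP(\,\cdot\,).
\]
Set $V_\ell=\ell(\chi_N+\sqrt\ell)$, so that $V_{\ell'}\leq(\ell'/\ell)^{3/2}V_\ell$ for $\ell'\geq\ell$.

\subsection{The main estimate}

\begin{definition}\label{def:block}
Let $n\geq n_0$ and $k\in\{0,r\}$. Let $M=\max_x(\log H(x)-x/u)$, and let $x_*$ be the smallest maximizer. With $\gamma_0$ as in Lemma \ref{lem:tilt}, put
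\[
d=\frac1u\Big(\log\sum_{y>k}H(y)G_k(y)-M\Big)_+,\qquad
\gamma=\max\Big\{\gamma_0,\ \frac1u\sup_{y\geq k}\Big(|\log G_k(y)|-\frac y{2u}\Big)\Big\}.
\]
A \emph{block variable} is a variable $\zeta\geq0$ such that $\E[\zeta^p\mid H,(a_i,b_i)_i]\leq C_p$ for all $p$. Given a block variable, set $\kappa=1+\gamma+\zeta$.
\end{definition}

The number $d$ measures, in units of $u$, the cost of bringing the polymer within distance about $r$ of the wall. By \eqref{eq:G} and a dyadic decomposition, $\gamma\preceq1$.

Let $\zeta_1$ be the average of $u^{-1}(\log Z^{>k}_{s,t}(y,y))_-$ over $y>k$, with weights proportional to $H(y)G_k(y)$, and let $\zeta_1=0$ if these weights all vanish. It is a block variable by Lemma \ref{lem:lower}(1). Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\log\langle H,Z^{>k}_{s,t}G_k\rangle\geq M+(d-\zeta_1)u\qquad\text{if }d>0 .
\end{equation}

\begin{theorem}\label{thm:near}
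For every $p\geq1$,
\[
\hE\big[\kappa^p(1+d)^{-4}\big]\leq C_pV_r .
\]
The constant depends on the moment bounds of $\zeta$, but not on $N$, $n$ or $\beta$.
\end{theorem}

\begin{proof}
Let $m_\ell=\max_{x<\ell}\log H(x)$ and
\[
\Theta=\sup\left\{\frac{\hP\big(\log\langle H,G_\ell\rangle\leq m_\ell+K\sqrt\ell\big)}{K^4V_\ell}\ :\ \ell\geq\lfloor n_0^{2/3}\rfloor,\ K\geq1\right\}.
\]
This is finite because $\hP$ has mass $N+1$. We first prove the theorem with $C_p\Theta$ in place of $C_p$, and then use that version to bound $\Theta$.

\smallskip
\emph{Step 1: decoupling.} Let $k\leq\ell$, and let $\mathcal A$ be an event determined by $(a_i,b_i)_{i<\ell}$. These variables are independent of $(H,G_\ell)$. By \eqref{eq:G} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:decouple}
\begin{split}
\hP\Big(\mathcal A,\ \log\sum_{y\geq\ell}H(y)G_k(y)\leq m_\ell+\sqrt\ell\Big)
&\leq\Theta V_\ell\,\E\Big[\mathbf 1_{\mathcal A}\Big(1+\frac{|\log(a_k\cdots a_{\ell-1})|}{\sqrt\ell}\Big)^4\Big]\\
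&\leq C\Theta V_\ell\,\PP(\mathcal A)^{1/2}.
\end{split}
\end{equation}

\smallskip
\emph{Step 2: the estimate with $\Theta$.} Fix $K\geq1$ and $J\geq0$, and let $\ell_j=4^j\lceil2K^2r\rceil$. Let $\mathcal A_0$ be the sure event. For $j\geq1$, let $\mathcal A_j$ be the event that $|\log G_k(y)|\geq y/(2u)$ for some $y\in[\ell_{j-1},\ell_j)$. By \eqref{eq:G}, $\PP(\mathcal A_j)\leq C_p2^{-jp}$.

Let $j$ be the largest index for which $\mathcal A_j$ occurs. Then $\gamma$ equals the variable $\gamma^{(j)}\leq\gamma$ obtained by restricting the supremum to $y<\ell_j$. If $d\leq K$, we also have $x_*<\ell_j$. Otherwise $x_*\geq2Kr$, so that
\[
\log G_k(x_*)\leq Ku-x_*/u\leq-x_*/(2u),
\]
which contradicts the choice of $j$. Hence $M+Ku\leq m_{\ell_j}+\sqrt{\ell_j}$, and \eqref{eq:decouple} gives
\[
\hP(d\leq K,\ \gamma\geq J)\leq C\Theta\sum_{j\geq0}V_{\ell_j}\,\PP(\mathcal A_j,\ \gamma^{(j)}\geq J)^{1/2}\leq C_p\Theta K^3(1+J)^{-p}V_r .
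\]
Sum over dyadic values of $K$ and $J$, and integrate $\zeta$ conditionally on $H$ and $(a_i,b_i)_i$. We obtain
\begin{equation}\label{eq:withTheta}
\hE\big[\kappa^p(1+d)^{-4}\big]\leq C_p\Theta V_r .
\end{equation}

\smallskip
\emph{Step 3: large $K$.} Apply \eqref{eq:decouple} with $(\ell,\lceil K^2\ell\rceil)$ in place of $(k,\ell)$. It shows that the ratio defining $\Theta$ is at most $C\Theta/K$. So the ratio is at most $\Theta/2$ when $K$ exceeds some constant $K_0$.

\smallskip
\emph{Step 4: bounded $K$.} Given $\ell$, choose $n\geq n_0$ with $r=\ell$, and take $k=r$. We must bound the mass of
\[
E_0=\{\log\langle H,G_r\rangle\leq m_r+K_0u\}.
\]
Since $m_r\leq M+u$, we have $d\leq K_0+1$ on $E_0$. By \eqref{eq:withTheta}, there is a constant $J$ with $\hP(E_0,\gamma>J)\leq\Theta V_r/4$. If $\gamma\leq J$, then $\log G_r(r)\geq-(J+1)u$. Put $\widetilde G=Z^{>r}_{s,t}G_r$ and $K_1=K_0+J+1$. Proposition \ref{prop:stat} lets us replace $G_r/G_r(r)$ by $\widetilde G/\widetilde G(r)$, so
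\[
\hP(E_0)\leq\tfrac14\Theta V_r+\hP(E_1),\qquad E_1=\{\log\langle H,\widetilde G\rangle\leq\log\widetilde G(r)+m_r+K_1u\}.
\]
By Lemma \ref{lem:upper}, we may take the block variable
\[
\zeta=\zeta_1+\frac1u\Big(\log\sum_ye^{|y-r|/u}Z^{>r}_{s,t}(r,y)\Big)_+.
\]
Then $\log\widetilde G(r)\leq\kappa u$ and $\log G_r(r)\geq-\kappa u$. By \eqref{eq:jensen}, $d\leq2\kappa+K_1+1$ on $E_1$. So \eqref{eq:withTheta} with $p=5$ gives a constant $J'$ with $\hP(E_1,\kappa>J')\leq\Theta V_r/4$. With $K_2=K_1+2J'$, we get
\[
\hP(E_0)\leq\tfrac12\Theta V_r+\hP(E_2),\qquad E_2=\{\log\langle H,\widetilde G\rangle\leq\log G_r(r)+m_r+K_2u\}.
\]

Given $H$, the event $E_2$ depends only on $G_r$ and on weights at positions larger than $r$. Apply Lemma \ref{lem:lower}(2) in the block, with $A=K_2+1$ and with $x$ attaining $m_r$. The paths in that lemma only use weights at positions at most $r$. So, conditionally on $H$ and $E_2$, with probability at least $c$ we have
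\[
\langle H_t,G_r\rangle\geq e^{m_r+(K_2+1)u}G_r(r)\geq e^u\langle H,\widetilde G\rangle.
\]
The inequality $\langle H_t,G_r\rangle\geq\langle H,\widetilde G\rangle$ always holds. By \eqref{eq:mart}, for $s\geq n$,
\[
c\,u\,\PP(E_2)\leq\phi_r(s+n)-\phi_r(s).
\]
If $N\geq2n$, the sum of the right side over $n\leq s\leq N-n$ is at most $n(\phi_r(N)-\phi_r(n))$. Here $\phi_r(N)\leq\chi_N$ and $\phi_r(n)\geq\E\log Z^{>0}_{0,n}(0,r)\geq-Cu$. There are at most $2n$ other values of $s$. Therefore
\[
\hP(E_2)\leq2n+Cn(\chi_N+u)/u\leq CV_r .
\]
Together with Step 3, this gives $\Theta\leq\Theta/2+C$. Hence $\Theta\leq2C$, and \eqref{eq:withTheta} completes the proof.
\end{proof}

\subsection{A finite-size criterion}
From now on $k=0$. We assume that $n\geq n_0$ and that, for some fixed $A$,
\begin{equation}\label{eq:hyp}
\text{there is $\beta_1\geq\beta$ with $|\beta_1|\leq A$ and $nF(\beta_1)\leq Au$.}
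\end{equation}
Constants may depend on $A$. By monotonicity in $\beta$, all three quantities in Lemma \ref{lem:wall} are then $\preceq u$.

For $s\leq v\leq t$, let
\[
Y_v=\langle H_v,Z^{>0}_{v,t}G_0\rangle
\]
be the partition function with contacts allowed up to time $v$, and let $\Q^v$ be the corresponding polymer measure. Then $Y_v$ is nondecreasing in $v$, and $\E\log Y_v=\chi_v$ by \eqref{eq:mart}. For $v<v'<t$, the ratio $Y_v/Y_{v'}$ is the $\Q^{v'}$-probability of no contact in $(v,v']$. So Lemma \ref{lem:fkg} gives, even without \eqref{eq:hyp},
\begin{equation}\label{eq:gain}
\log(Y_{v'}/Y_v)\leq\Delta_{v,v'+1},\qquad \chi_{s+n-1}-\chi_s\leq\E\Delta_n .
\end{equation}

Define
\begin{gather*}
\zeta_2=\frac1u\big(\log Z^{>0}_{s,t}(x_*,x_*+r)\big)_-,\qquad
\zeta_3=\frac1u\Big(\log\sum_{s<v<t}\sum_xe^{x/u}Z_{s,v}(x,0)\Big)_+,\\
\zeta_4=\frac1u\Big(\log\sum_{s<v<t}\sum_ye^{y/u}Z^{>0}_{v,t}(0,y)\Big)_+ .
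\end{gather*}
Lemmas \ref{lem:lower} and \ref{lem:upper} show that $\zeta_2$ and $\zeta_4$ are block variables. So is $\zeta_3$. To see this, split the path at its first contact after $s$. The first part is bounded by Lemma \ref{lem:upper}, up to one factor $w/w^{\mathrm{full}}$, and the second by Lemma \ref{lem:wall}.

\begin{lemma}\label{lem:block}
Let $\zeta\geq\zeta_1+\dots+\zeta_4$ be a block variable. The paths counted by $Y_s$ with $X_t\geq r$ weigh at least $e^{M-\kappa u}$. Moreover
\[
Y_{t-1}-Y_s\leq e^{M+\kappa u},\qquad \log(Y_{t-1}/Y_s)\leq Cu\,\kappa^9(1+d)^{-8}.
\]
\end{lemma}

\begin{proof}
The paths from $x_*$ to $x_*+r$ weigh at least
\[
\exp\Big(M+\frac{x_*}u-\zeta_2u-\gamma u-\frac{x_*+r}{2u}\Big)\geq e^{M-\kappa u}.
\]
With \eqref{eq:jensen}, this gives $Y_s\geq e^{M+(d-\kappa)u}$. Splitting paths at their last contact,
\begin{equation}\label{eq:last}
Y_{t-1}-Y_s=\sum_{s<v<t}H_v(0)\sum_yZ^{>0}_{v,t}(0,y)G_0(y)\leq e^{M+(\zeta_3+\zeta_4+\gamma)u}.
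\end{equation}
Thus $\log(Y_{t-1}/Y_s)\leq\log(1+e^{(2\kappa-d)u})$. This is always at most $3\kappa u$, and it is at most $e^{-d/2}$ when $d>4\kappa$.
\end{proof}

\begin{corollary}\label{cor:criterion}
Under \eqref{eq:hyp}, inequality \eqref{eq:criterion} holds for all $N$. In particular, there is $\varepsilon_0=\varepsilon_0(A)>0$ such that $\E\Delta_n\leq\varepsilon_0u$ implies $\sup_N\chi_N<\infty$ and $F(\beta)=0$.
\end{corollary}

\begin{proof}
Bound $\log(Y_{t-1}/Y_s)$ by the geometric mean of $\Delta_{s,t}$ and the bound of Lemma \ref{lem:block}. Apply the Cauchy--Schwarz inequality conditionally on $H$ and $(a_i,b_i)_i$, and then Theorem \ref{thm:near}. This gives
\[
\hE\log(Y_{t-1}/Y_s)\leq C(u\,\E\Delta_n)^{1/2}\,\hE\big[(1+\gamma)^5(1+d)^{-4}\big]\leq C(u\,\E\Delta_n)^{1/2}V_r .
\]
The left side equals $\sum_{s=0}^N(\chi_{s+n-1}-\chi_s)\geq(n-1)(\chi_N-\chi_{n-1})$, and $\chi_{n-1}\leq Cu$ by \eqref{eq:gain}. Dividing by $n-1$ gives \eqref{eq:criterion}. If $\E\Delta_n/u$ is small, the term $\chi_N$ on the right can be absorbed. Finally $\chi_N\geq\E L_{0,N}$, so a bound on $\chi_N$ forces $F(\beta)=0$.
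\end{proof}

\begin{corollary}\label{cor:finite}
The threshold $\beta_c$ is finite, and $F(\beta_c)=0$.
\end{corollary}

\begin{proof}
We have $F(\beta)\geq\E L_{0,1}$, which is positive for large $\beta$. Next take $n=n_0$ and $\beta_1=0$. Then \eqref{eq:hyp} holds with the same $A$ for all $\beta\leq0$. By dominated convergence, $\E\Delta_{n_0}\to0$ as $\beta\to-\infty$. So $F(\beta)=0$ for very negative $\beta$. The last claim follows from the continuity of the convex function $F$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We first prove the differential inequality. We then pass from $\chi_N$ to $\Delta_N$ and conclude.

\subsection{The differential inequality}
Let $\beta\leq\beta_c$. Then \eqref{eq:hyp} holds for all $n$ with $\beta_1=\beta_c$, so the constants below do not depend on $\beta$.

For $1\leq\tau\leq v$, let $q(\tau,v)=\E\,\Q^v(X_\tau=0)$. By Proposition \ref{prop:stat}, it does not depend on the final time $t\geq v$. By Lemma \ref{lem:fkg}, it is nondecreasing in $v$. Hence
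\begin{equation}\label{eq:Lambda}
\Lambda_m:=\sum_{\tau=1}^Nq\big(\tau,\min(\tau+m,N)\big)
\end{equation}
is nondecreasing in $m$, and $0\leq\Lambda_m\leq\sum_\tau q(\tau,N)=\partial_\beta\chi_N$.

Similarly, the law of $\xi_v=\log(Y_v/Y_{v-1})=-\log\Q^v(X_v>0)$ does not depend on $t$. Lemma \ref{lem:block} and Theorem \ref{thm:near} with $n=n_0$ give
\begin{equation}\label{eq:xi}
\sum_{v=1}^N\E\,\xi_v^2\leq C(\chi_N+1).
\end{equation}

\begin{proposition}\label{prop:scale}
There are an integer $R\geq2$ and constants $c,C_0>0$ such that, if $n$ is a power of $R$ and $C_0\leq u\leq\chi_N/C_0$, then
\[
\Lambda_n-\Lambda_{n/R}\geq c\,\chi_N .
\]
\end{proposition}

When $\chi_N$ is large, at least $c\log\chi_N$ powers of $R$ satisfy this condition. Summing over them proves \eqref{eq:diff}.

\begin{proof}
We choose constants in the following order: a large integer $Q$, with $K=Q^{1/10}$; a small $\delta$; a large multiple $R$ of $Q$; a large $B$; and finally $C_0$. Put
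\[
s_1=t-n/Q,\qquad m=n/R,\qquad D=\log(Y_{t-1}/Y_{s_1}).
\]
Define
\[
\zeta_5=\frac1u\Big(\log\sum_{s_1<v<t}\sum_ye^{Q^{1/3}y/(2u)}Z^{>0}_{v,t}(0,y)\Big)_+,\qquad
\zeta_6=\frac{R^{1/6}}u\max_{0\leq i<R}\Delta_{s+im,\,s+(i+1)m+1}.
\]
By Lemma \ref{lem:upper} at length $n/Q$ and Lemma \ref{lem:wall} at length $m+1$, these are block variables whose moment bounds do not depend on $Q$ or $R$. We take $\zeta=\zeta_1+\dots+\zeta_6$. Finally, let
\[
\mathcal I=\sum_{s<\tau<t-m}\big(\Q^{t-1}(X_\tau=0)-\Q^{\tau+m}(X_\tau=0)\big).
\]
Every term is nonnegative by Lemma \ref{lem:fkg}, and by \eqref{eq:Lambda},
\begin{equation}\label{eq:Iupper}
\sum_{s=0}^{N-n}\E\,\mathcal I\leq n(\Lambda_n-\Lambda_m).
\end{equation}

\smallskip
\emph{Step 1: there are many good blocks.} Call the block \emph{good} if
\[
s\leq N-n,\qquad\kappa\leq K,\qquad D\geq\delta u,\qquad\sum_{s<v<t}\xi_v\mathbf 1_{\xi_v>B}\leq\delta u/8 .
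\]
As in Corollary \ref{cor:criterion}, $\hE D\geq(n/Q-1)(\chi_N-Cu)\geq n\chi_N/(2Q)$. Note that $uV_r\leq2n\chi_N$. By \eqref{eq:gain}, Lemma \ref{lem:block} and Theorem \ref{thm:near},
\begin{gather*}
\hE[D;\,s>N-n]\leq Cnu,\qquad \hE[D;\,\kappa>K]\leq CK^{-20}n\chi_N=CQ^{-2}n\chi_N,\\
\hE[D;\,D<\delta u]\leq\hE\sqrt{\delta uD}\leq C\sqrt\delta\,n\chi_N .
\end{gather*}
We choose $Q$, $\delta$ and $C_0$ so that these three terms add up to at most $n\chi_N/(4Q)$. Since $D\leq3\kappa u$, the first three conditions hold on a set of $\hP$-mass at least $n\chi_N/(12QKu)$. By \eqref{eq:xi} and Markov's inequality, the fourth fails, for $s\leq N-n$, on a set of mass at most $Cn\chi_N/(B\delta u)$. For large $B$ we conclude that
\begin{equation}\label{eq:good}
\hP(\text{good})\geq c\,n\chi_N/u .
\end{equation}

\smallskip
\emph{Step 2: early contacts and late gains.} Consider a good block, and write $Y=Y_{t-1}$. Choose $R$ with $KR^{-1/6}\leq\delta/8$. By \eqref{eq:gain} and $\zeta_6\leq K$, the function $\log Y_v$ increases by at most $\delta u/8$ on each interval $[s+im,s+(i+1)m]\cap[s,t-1]$. Let $v$ be the first point of $s_1+m\mathbb N$ with $\log(Y_v/Y_{s_1})\geq\delta u/4$. Since $D\geq\delta u$, this point exists and satisfies $v+m<t$. Moreover
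\begin{equation}\label{eq:split}
Y_{v+m}\leq e^{\delta u/2}Y_{s_1}\leq e^{-\delta u/2}Y .
\end{equation}
Let $\mathcal N$ be the number of contacts in $(s_1,v]$. By Lemma \ref{lem:fkg} and the inequality $1-e^{-\xi}\geq\xi/(1+\xi)$,
\begin{equation}\label{eq:early}
\Q^{t-1}(\mathcal N)\geq\sum_{s_1<\tau\leq v}\Q^\tau(X_\tau=0)=\sum_{s_1<\tau\leq v}(1-e^{-\xi_\tau})\geq\frac{\delta u}{8(1+B)} .
\end{equation}

\smallskip
\emph{Step 3: creating a near tie.} Apply $T_\lambda$ with $0\leq\lambda\leq6K$, keeping $v$ and $Y$ fixed. Write $Y_\tau(\lambda)$ and $\Q^\tau_\lambda$ for the transformed objects.

Paths with $X_t\leq r/2$ keep their weight. As in \eqref{eq:last}, with $\zeta_5$ in place of $\zeta_4$, the paths with a contact in $(s_1,t)$ and $X_t>r/2$ have transformed weight at most
\[
\exp\big(M+7Ku-(Q^{1/3}-1)u/4\big)\leq e^{M-Ku}\leq Y_{s_1}(0).
\]
The first inequality holds for large $Q$, and the second comes from Lemma \ref{lem:block}. It follows that
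\begin{equation}\label{eq:touch}
Y_\tau(\lambda)-Y_{s_1}(\lambda)\leq Y_\tau(0)\qquad\text{for }s_1<\tau<t .
\end{equation}

On the other hand, Lemmas \ref{lem:block} and \ref{lem:tilt} give $Y_{s_1}(6K)\geq e^{M+2Ku}$, while $Y\leq2(Y-Y_s(0))\leq2e^{M+Ku}$. So $Y_{s_1}(6K)\geq Y$. We also have $Y_{s_1}(0)\leq e^{-\delta u}Y$, and $\log Y_{s_1}(\lambda)$ is $u$-Lipschitz. Hence there is an interval in $[0,6K]$, of length at least $\delta/4$, on which
\[
e^{-\delta u/4}Y\leq Y_{s_1}(\lambda)\leq Y .
\]
Take $\lambda$ in this interval. By \eqref{eq:touch}, $Y_{t-1}(\lambda)\leq2Y$. No path has lost weight, so $\Q^{t-1}_\lambda(\mathcal N)\geq\frac12\Q^{t-1}_0(\mathcal N)$. By \eqref{eq:touch} and \eqref{eq:split},
\[
\Q^{v+m}_\lambda(\mathcal N)\leq n\,Y_{v+m}(0)/Y_{s_1}(\lambda)\leq ne^{-\delta u/4}.
\]
Keep only the terms $s_1<\tau\leq v$ in $\mathcal I$, and use Lemma \ref{lem:fkg} and \eqref{eq:early}. For $C_0$ large,
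\[
\mathcal I\circ T_\lambda\geq\Q^{t-1}_\lambda(\mathcal N)-\Q^{v+m}_\lambda(\mathcal N)\geq cu .
\]

\smallskip
\emph{Step 4: conclusion.} On a good block $\gamma_0\leq K$, so $\rho_\lambda\geq c$ for $0\leq\lambda\leq6K$. By Lemma \ref{lem:tilt} and Fubini's theorem,
\[
6K\,\E\,\mathcal I=\E\int_0^{6K}\rho_\lambda\,\mathcal I\circ T_\lambda\,d\lambda\geq c\,u\,\PP(\text{good}).
\]
Sum over $s\leq N-n$, and compare \eqref{eq:good} with \eqref{eq:Iupper}.
\end{proof}

\subsection{From the stationary profile to a fixed endpoint}

\begin{lemma}\label{lem:transfer}
Fix $\varepsilon>0$. The variables $\Delta_{0,N}(y)/(1+\chi_N)$, for $N\geq1$ and $\varepsilon N^{2/3}\leq y\leq N$, form a tight family.
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Let $H^0=Z^{>0}_{0,N}(0,\cdot)$, and consider the nonnegative variables
\[
U_1=\log\frac{\langle H^0,G_0\rangle}{H^0(1)G_0(1)},\qquad U_2=\log\frac{\langle H_N,G_0\rangle}{\langle H^0,G_0\rangle}.
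\]
By \eqref{eq:mart} and Lemma \ref{lem:lower}, $\E U_1\leq CN^{1/3}$ and $\E U_2=\chi_N$. Use Lemma \ref{lem:tilt} with $r=y$. Given $\eta>0$, choose $\lambda=\lambda(\varepsilon,\eta)$ such that $U_1\leq\lambda\sqrt y/2$ with probability at least $1-\eta$. On this event, after applying $T_{-\lambda}$, at least half of $\langle H^0,G_0\rangle$ comes from positions at most $y$. Since $\Delta_{0,N}(\cdot)$ is nonincreasing,
\[
\Delta_{0,N}(y)\leq U_2\circ T_{-\lambda}+\log2 .
\]
Choose $c$ with $\PP(\rho_{-\lambda}<c)\leq\eta$. Then $\PP(U_2\circ T_{-\lambda}>x)\leq\eta+\chi_N/(cx)$ for all $x>0$.
\end{proof}

\subsection{Conclusion}
We have $|\log Z^{>0}_{0,N}(0,1)|\preceq N^{1/3}$. So Proposition \ref{prop:known}(3) gives
\begin{equation}\label{eq:mu}
\mu_N:=\E\log Z^{>0}_{0,N}(0,1)\sim\mu N^{1/3}\qquad\text{for some }\mu<0 .
\end{equation}
We also need a variance bound of the type used in \cite{NP95}.

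\begin{lemma}\label{lem:var}
For all $\beta$ and $N$, $\ \big(\E\,\Q_N(\mathcal C)\big)^2\leq2\alpha N\Var(\log Z_N)$.
\end{lemma}

\begin{proof}
The variables $2\alpha-1/W_{i-1,i}$ are independent and centered, with variance $2\alpha$. By integration by parts, the covariance of the $i$-th one with $\log Z_N$ is the mean probability that the path visits $(i-1,i)$. A path through $(i,i)$ visits that vertex. The claim follows from Bessel's inequality and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The threshold is finite by Corollary \ref{cor:finite}. In Steps 1 and 2 we fix $\beta<\beta_c$.

\smallskip
\emph{Step 1: $\chi_N$ is bounded.} We have $\chi_N(\beta_c)\leq CN^{1/3}$ by \eqref{eq:gain} and Lemma \ref{lem:wall}. If $\chi_N(\beta)$ is large, then \eqref{eq:diff} holds on all of $[\beta,\beta_c]$. Integrating it gives
\[
\log\chi_N(\beta)\leq e^{-c(\beta_c-\beta)}\log\chi_N(\beta_c).
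\]
Hence $\chi_N(\beta)=o(N^{1/3})$.

Let $n=\lfloor\varepsilon N\rfloor$. Extend paths from position $1$ to $r$, and then from $r$ to $1$, each in time $n$. By Lemma \ref{lem:lower},
\[
\E\Delta_N+\mu_N\leq\E\log Z_{0,N+n}(0,r)+Cu\leq\E\Delta_{0,N+n}(r)+\mu_{N+2n}+2Cu .
\]
Lemma \ref{lem:transfer} and the bound $\Delta_{0,N+n}(r)\preceq N^{1/3}$ give $\E\Delta_{0,N+n}(r)=o(N^{1/3})$. Using \eqref{eq:mu} and letting $\varepsilon\to0$, we get $\E\Delta_N=o(N^{1/3})$. Corollary \ref{cor:criterion} now yields $\sup_N\chi_N<\infty$.

\smallskip
\emph{Step 2: proof of (1).} We first show that the polymer moves far from the wall at some time after $N/2$. Fix a large integer $L$. Let $m=\lfloor N/(2L)\rfloor$, $t_i=N-im$ for $0\leq i\leq L$, and $n=\lfloor\varepsilon m\rfloor$. Set
\[
\Xi_i=\max_{x,y\leq r}\log Z_{t_i,t_{i-1}}(x,y)\quad(1\leq i\leq L),\qquad \Xi_0=\max_{y\leq r}\log Z_{0,t_L}(0,y).
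\]
Extend the maximizing endpoints to the wall in time $n$, using independent weights. By \eqref{eq:ott} and Lemmas \ref{lem:lower} and \ref{lem:wall}, $\Xi_0\preceq N^{1/3}$ and $|\Xi_i|\preceq m^{1/3}$ for $i\geq1$. By Step 1 and \eqref{eq:mu},
\[
\E\,\Xi_i\leq\E L_{0,m+2n}+Cu\leq\big(\mu+C\varepsilon^{1/3}+o(1)\big)m^{1/3}.
\]
Fix $\varepsilon$, independent of $L$, such that this is at most $\mu m^{1/3}/2$ for large $N$. The $\Xi_i$ are independent. By Chebyshev's inequality, $\sum_{i\geq1}\Xi_i\leq-cL^{2/3}N^{1/3}$ with probability at least $1-C/L$.

The paths with $X_{t_i}\leq r$ for all $i$ weigh at most $(r+1)^L\exp(\sum_{i\geq0}\Xi_i)$, whereas $-L_{0,N}\preceq N^{1/3}$. So for large $N$, with probability at least $1-C/L$, they have $\Q_N$-measure at most $1/2$. In that case $\Q_N(X_{t_i}>r)\geq1/(2L)$ for some $i\geq1$. By Lemma \ref{lem:fkg},
\[
-\log\Q_N\big(\text{no contact in }(0,N/2]\big)\leq\log(2L)+\max_i\Delta_{0,t_i}(r).
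\]
For fixed $L$, the right side is tight by Lemma \ref{lem:transfer} and Step 1. Since $L$ is arbitrary, the left side is tight. The symmetry $(i,j)\mapsto(N-j,N-i)$ gives the same for $[N/2,N)$. The two events are increasing, hence positively correlated, so $\Delta_N$ is tight. Finally,
\[
\log\Q_N(e^{\varepsilon\mathcal C})=\Delta_N(\beta+\varepsilon)-\Delta_N(\beta),
\]
which is tight when $\beta+\varepsilon<\beta_c$.

\smallskip
\emph{Step 3: proof of (2).} The upper bound is in Lemma \ref{lem:wall}. Let $A=|\beta_c|+1$, and suppose that $\E\Delta_n(\beta_c)<\varepsilon_0(A)u$ for some $n\geq n_0$. By continuity, this inequality and \eqref{eq:hyp} both hold for some $\beta=\beta_1>\beta_c$. Corollary \ref{cor:criterion} gives $F(\beta)=0$, a contradiction. For $2\leq n<n_0$ we simply have $\E\Delta_n>0$.

\smallskip
\emph{Step 4: proof of (3).} The first claim follows from \eqref{eq:mu} and the definition of $F$. The bound on $F$ is a smoothing effect of disorder, in the spirit of \cite{GT06}. Since $F$ is $1$-Lipschitz, we may assume that $\beta\leq\beta_c+1$. Summing \eqref{eq:gain} over consecutive blocks gives $(n-1)F(\beta)\leq\E\Delta_n(\beta)$. Take $n=\lceil(A/F(\beta))^{3/2}\rceil$ with $A$ a large constant. By convexity and (2),
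\[
(\beta-\beta_c)\,\E\,\Q_n(\mathcal C)\geq\E\Delta_n(\beta)-\E\Delta_n(\beta_c)\geq n^{1/3}.
\]
By Lemmas \ref{lem:lower} and \ref{lem:wall}, $\Var(\log Z_n)\leq Cn^{2/3}$. So Lemma \ref{lem:var} gives $\E\,\Q_n(\mathcal C)\leq Cn^{5/6}$. Therefore $\beta-\beta_c\geq cn^{-1/2}\geq cF(\beta)^{3/4}$.
\end{proof}

\section{Asymptotics of the free energy}\label{sec:asym}

In this section we prove Theorem \ref{main2}.

\subsection{The Tracy--Widom phase and the critical point}
By definition,
\begin{equation}\label{eq:p2p}
\log Z_N-fN=\log Z^{>0}_{0,N}(0,1)+\log w(0,N)+\Delta_N .
\end{equation}
A path counted by $\Zl_N$ that does not end at $(N,N)$ has $X_N\geq1$ and no later contact. The paths ending at $(N,N)$ weigh at most $W_{N,N}/W_{N-1,N+1}$ times those ending at $(N-1,N+1)$. By Lemma \ref{lem:fkg},
\begin{equation}\label{eq:p2l}
0\leq\log\Zl_N-\log Z_N^{\mathrm{line},>0}\leq\Delta_N+\log\big(1+W_{N,N}/W_{N-1,N+1}\big).
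\end{equation}
For $\beta<\beta_c$, the sequence $\Delta_N$ is tight. Part (1) then follows from Proposition \ref{prop:known}(3) and (4).

At $\beta_c$ we have $\Delta_N\preceq N^{1/3}$, so \eqref{eq:p2p} and \eqref{eq:p2l} give tightness. The terms of \eqref{eq:p2p}, divided by $N^{1/3}$, are uniformly integrable. By Theorem \ref{main}(2), the mean of any subsequential limit exceeds that of $F_{\mathrm{GSE}}$ by at least $c/\sigma$. This proves part (2).

\subsection{The Gaussian phase}
Fix $\beta>\beta_c$ and write $F=F(\beta)$. Constants may now depend on $\beta$.

\subsubsection*{Approximate additivity}
We claim that, uniformly in $0\leq v\leq N$,
\begin{equation}\label{eq:defect}
0\leq L_{0,N}-L_{0,v}-L_{v,N}\preceq N^{1/4}.
\end{equation}
Choose $n$ with $\E L_{0,n}\geq3nF/4$. Superadditivity over blocks of length $n$ gives
\[
\PP\big(L_{s,t}<F(t-s)/2\big)\leq C_p(t-s)^{-p}.
\]
Let $k=\lceil N^{1/8}\rceil$. By Lemma \ref{lem:wall}, outside an event of probability $C_pN^{-p}$ we have $J_{s,t}\leq L_{s,t}-Fk/4$ for all $0\leq s<t\leq N$ with $t-s\geq k$. The $\Q_N$-probability that $s$ and $t$ are consecutive contacts, counting $0$ and $N$ as contacts, is at most $e^{J_{s,t}-L_{s,t}}$. So for large $N$, with $\Q_N$-probability at least $1/2$, there are contacts $s\leq v\leq t$ with $t-s\leq k$.

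Now use $L_{0,s}\leq L_{0,v}-L_{s,v}$ and $L_{t,N}\leq L_{v,N}-L_{v,t}$. The middle expression in \eqref{eq:defect} is then at most
\[
C\log N+3\max_{v-k\leq s\leq t\leq v+k}|L_{s,t}|\preceq N^{1/4}.
\]
On the exceptional event we use $|L_{s,t}|\preceq N$. This proves \eqref{eq:defect}.

\subsubsection*{The point-to-point free energy}
Applying \eqref{eq:defect} at the lengths $2^jN$ gives $0\leq NF-\E L_{0,N}\leq CN^{1/4}$. Now fix $n$, and cut $[0,N]$ into blocks of length $n$ and one shorter block. Merge neighbouring blocks in pairs, repeatedly. At the $j$-th stage there are at most $CN/(2^jn)$ merges. Their defects in \eqref{eq:defect} are independent and have $L^2$ norm at most $C(2^jn)^{1/4}$. After centering, $L_{0,N}$ therefore differs in $L^2$ from the sum of the block free energies by at most
\[
C\sum_{j\geq1}\Big(\frac N{2^jn}\Big)^{1/2}(2^jn)^{1/4}\leq C\sqrt N\,n^{-1/4}.
\]
Let $N\to\infty$ and then $n\to\infty$. We find that $\Var(L_{0,N})/N$ has a limit $\varsigma^2$. The central limit theorem for i.i.d.\ blocks shows that $(L_{0,N}-NF)/\sqrt N$ converges to a centered Gaussian of variance $\varsigma^2$. By convexity,
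\[
\E\,\Q_N(\mathcal C)\geq\frac{\E\Delta_N(\beta)-\E\Delta_N(\beta_c)}{\beta-\beta_c}\geq cN
\]
for large $N$. So $\varsigma>0$ by Lemma \ref{lem:var}.

\subsubsection*{The point-to-line free energy}
Let $e^{A_s}$ be the total $w$-weight of the paths from $(s,s)$ to the line $i+j=2N$ that do not return to the diagonal, not counting their first vertex. Splitting at the last contact and using $L_{0,s}\leq L_{0,N}-L_{s,N}$, we get
\[
0\leq\log\Zl_N-\log Z_N\leq\log(N+1)+\max_sA_s+\max_s(-L_{s,N}).
\]
The last term is $\preceq N^{2/5}$ by Lemma \ref{lem:lower}. We have $A_N=0$, and for $1\leq s<N$,
\[
\log Z^{>0}_{0,s+1}(0,2)+A_s\leq A_0 .
\]
The first term uses only rows $i<s$, so it is independent of $(A_{s'})_{s'\geq s}$. By \eqref{eq:ott} and Proposition \ref{prop:known}(4), $N^{-1/3}\max_sA_s$ is tight. Hence $(\log\Zl_N-\log Z_N)/\sqrt N\to0$ in probability. This completes the proof of Theorem \ref{main2}. \qed

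\begin{thebibliography}{BBCS18}

\bibitem[AB87]{AB87} M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation models, \emph{Comm. Math. Phys.} 108 (1987).

\bibitem[BBCS18]{BBCS18} J. Baik, G. Barraquand, I. Corwin and T. Suidan, Pfaffian Schur processes and last passage percolation in a half-quadrant, \emph{Ann. Probab.} 46 (2018).

\bibitem[BR01]{BR01} J. Baik and E. M. Rains, The asymptotics of monotone subsequences of involutions, \emph{Duke Math. J.} 109 (2001).

\bibitem[BC23]{BC23} G. Barraquand and I. Corwin, Stationary measures for the log-gamma polymer and KPZ equation in half-space, \emph{Ann. Probab.} 51 (2023), arXiv:2203.11037.

\bibitem[BCD25]{BCD25} G. Barraquand, I. Corwin and S. Das, KPZ exponents for the half-space log-gamma polymer, \emph{Probab. Theory Related Fields} (2025).

\bibitem[BCD21]{BCD21} G. Barraquand, I. Corwin and E. Dimitrov, Fluctuations of the log-gamma polymer free energy with general parameters and slopes, \emph{Probab. Theory Related Fields} 181 (2021), arXiv:2012.12316.

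\bibitem[BW23]{BW23} G. Barraquand and S. Wang, An identity in distribution between full-space and half-space log-gamma polymers, \emph{Int. Math. Res. Not.} (2023), arXiv:2108.08737.

\bibitem[BSS24]{BSS24} R. Basu, T. Sepp\"al\"ainen and X. Shen, Temporal correlation in the inverse-gamma polymer, \emph{Comm. Math. Phys.} 405 (2024), arXiv:2305.11086.

\bibitem[BSS14]{BSS14} R. Basu, V. Sidoravicius and A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem, arXiv:1408.3464.

\bibitem[DS24]{DS24} S. Das and C. Serio, Convergence to stationary measures for the half-space log-gamma polymer, arXiv:2402.16834.

\bibitem[DZ24]{DZ24} S. Das and W. Zhu, The half-space log-gamma polymer in the bound phase, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem[DZ26]{DZ26} D. Dauvergne and L. Zhang, The directed landscape in half-space, arXiv:2604.10020.

\bibitem[DT16]{DT16} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, \emph{Comm. Math. Phys.} 343 (2016).

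\bibitem[GT06]{GT06} G. Giacomin and F. L. Toninelli, Smoothing effect of quenched disorder on polymer depinning transitions, \emph{Comm. Math. Phys.} 266 (2006).

\bibitem[Gin24]{Gin24} V. Ginsburg, Pinning, diffusive fluctuations, and Gaussian limits for half-space directed polymer models, arXiv:2312.11439.

\bibitem[IMS22]{IMS22} T. Imamura, M. Mucciconi and T. Sasamoto, Solvable models in the KPZ class: approach through periodic and free boundary Schur measures, arXiv:2204.08420.

\bibitem[Kar85]{Kar85} M. Kardar, Depinning by quenched randomness, \emph{Phys. Rev. Lett.} 55 (1985).

\bibitem[Men86]{Men86} M. V. Menshikov, Coincidence of critical points in percolation problems, \emph{Soviet Math. Dokl.} 33 (1986).

\bibitem[Mol99]{Mol99} G. M. Molchan, Maximum of a fractional Brownian motion: probabilities of small values, \emph{Comm. Math. Phys.} 205 (1999).

\bibitem[NP95]{NP95} C. M. Newman and M. S. T. Piza, Divergence of shape fluctuations in two dimensions, \emph{Ann. Probab.} 23 (1995).

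\bibitem[Sep12]{Sep12} T. Sepp\"al\"ainen, Scaling for a one-dimensional directed polymer with boundary conditions, \emph{Ann. Probab.} 40 (2012).

\bibitem[Zha26]{Zha26} X. Zhang, Bulk directed landscape convergence and phase transitions in half-space models, arXiv:2602.23549.

\end{thebibliography}

\end{document}
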